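\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tQ}{\widetilde{Q}}
\newcommand{\tI}{\widetilde{I}}
\newcommand{\tb}{\widetilde{b}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\frakn}{\mathfrak{n}}
\newcommand{\bfU}{\mathbf{U}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\Gr}{\mathsf{Gr}}
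\newcommand{\Fl}{\mathsf{Fl}}
\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\sfC}{\mathsf{C}}
\newcommand{\udim}{\underline{\dim}\,}

\title[Folding and two conjectures of Geiss, Leclerc and Schr\"oer]{The folding procedure and two conjectures of Geiss, Leclerc and Schr\"oer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Geiss, Leclerc and Schr\"oer attached an algebra $H$ to every symmetrizable Cartan matrix with a symmetrizer and an acyclic orientation. They conjectured that the convolution algebra of its locally free modules is the enveloping algebra $\bfU(\frakn)$ of the positive part of the Kac--Moody algebra, and that the Caldero--Chapoton functions of its indecomposable rigid locally free modules are the non-initial cluster variables. We prove both conjectures in all types by a variant of the Hall algebra ``folding procedure''. In addition, we obtain a generic basis, containing the cluster monomials, for every acyclic skew-symmetrizable cluster algebra with principal coefficients.
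\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This article concerns the algebras $H=H(C,D,\Omega)$ of \cite{GLS1}, where $C$ is a symmetrizable generalized Cartan matrix, $D$ a symmetrizer and $\Omega$ an acyclic orientation. They were designed to do for an arbitrary $C$, over the complex numbers, what path algebras do for a symmetric one. We prove two conjectures to this effect. Our tool is the folding procedure which Sala and Schiffmann \cite{SS}, following Varagnolo and Vasserot \cite{VV}, used to construct the Fock space of the circle quantum group.

We begin with the symmetric picture. Let $Q$ be an acyclic quiver. By a theorem of Schofield \cite{Sch,Lus}, the functions which measure the Euler characteristic of varieties of composition series of representations of $Q$ span an algebra isomorphic to $\bfU(\frakn)$. By a theorem of Caldero, Chapoton and Keller \cite{CC,CK}, the Euler characteristics of the quiver Grassmannians of indecomposable rigid representations are the coefficients of the cluster variables.

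In the symmetrizable case, the vector space at a vertex $i$ is replaced by a free module over $H_i=\C[\eps_i]/(\eps_i^{c_i})$, where $D=\mathrm{diag}(c_i)$. The resulting $H$-modules are called \emph{locally free}. Flags of locally free submodules define a convolution algebra $\calM(H)$, and there is a surjection $\eta_H\colon\bfU(\frakn)\to\calM(H)$ \cite{GLS3}. Grassmannians of locally free submodules of $M$ define a Laurent polynomial $X_M$, the \emph{Caldero--Chapoton function} of $M$ \cite{GLS5}.

\subsection{Main results}

No assumption is made below on the triple $(C,D,\Omega)$. The first result was conjectured in \cite{GLS3}; see also \cite{Gei}.

\begin{theorem*}[cf.\ Theorem~\ref{thm:enveloping}]
The homomorphism $\eta_H\colon\bfU(\frakn)\to\calM(H)$ is an isomorphism.
\end{theorem*}

Let $\calA$ be the cluster algebra with principal coefficients attached to $(C,\Omega)$. Every acyclic skew-symmetrizable exchange matrix arises from such a pair. The second result is the Caldero--Chapoton formula conjectured by Geiss, Leclerc and Schr\"oer (see \cite{GLS5,Mou,MS}).

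\begin{theorem*}[cf.\ Theorem~\ref{thm:CC}]
The assignment $M\mapsto X_M$ is a bijection from the isomorphism classes of indecomposable rigid locally free $H$-modules to the non-initial cluster variables of $\calA$.
\end{theorem*}

Passing from rigid modules to generic ones, we obtain:

\begin{theorem*}[cf.\ Theorem~\ref{thm:basis}]
The generic Caldero--Chapoton functions of $H$ form a basis of $\calA$ which contains all cluster monomials.
\end{theorem*}

\subsection{Folding}

The procedure of Hayashi and Misra--Miwa \cite{Hay,MM} sends a generator attached to a vertex of a cyclic quiver to a sum over the lifts of that vertex to the line. In \cite{VV,SS} it becomes a homomorphism of Hall algebras, defined by filtering a representation and passing to the associated graded one.

We apply this to the loops $\eps_i$, giving $\eps_i$ a degree proportional to $1/c_i$. The vertex $i$ then acquires one lift for each residue class of degrees modulo that of $\eps_i$, and these lifts are the vertices of an ordinary acyclic quiver $\tQ$. The associated graded of a filtered representation of $\tQ$ is a locally free $H$-module. The one-step filtration gives a folding homomorphism $\calM(H)\to\calM(\tQ)$, and with it the first theorem. Rigid modules require longer filtrations. For these we show that taking the associated graded of a subrepresentation preserves the Euler characteristic of Grassmannians.

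\subsection{Relation with earlier work}

The first theorem was proved for Dynkin types in \cite{GLS3}, and for type $\widetilde{C}_n$ with minimal symmetrizer in \cite{CG}. The second was proved for Dynkin types in \cite{GLS5}. Mou \cite{Mou} proved it in rank two and for the cluster variables obtained by almost sink and source mutations. Mou and Su \cite{MS} proved the second and third theorems in affine types. To our knowledge, the general cases were open.

Several ingredients come from elsewhere. The quiver $\tQ$ is the usual unfolding of $C$. Folding of cluster algebras is due to Dupont \cite{Dup} and Demonet \cite{Dem}, and Section~\ref{ss:seeds} gives a short proof of the case we need. Euler characteristics of quiver Grassmannians were computed from gradings in \cite{CI,Hau}. Lifts of $H$-modules to lattices appear in \cite{GLS6}, and the lifting step in Proposition~\ref{prop:rigid} is a graded form of an argument of \cite{GLS2}.

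A third conjecture of Geiss, Leclerc and Schr\"oer, the support conjecture for generalized preprojective algebras \cite{GLS4}, is not settled here. One of its consequences is; see Remark~\ref{rem:Pi}.

\subsection{Outline}

Section~\ref{s:modules} relates $H$-modules to filtered representations of $\tQ$. Section~\ref{s:recollections} states the known results that we use. In Section~\ref{s:folding} we construct the folding homomorphism and prove the first theorem. Section~\ref{s:rigid} extends the procedure to rigid modules, and Section~\ref{s:cluster} contains the proofs of the other two theorems.

\subsection*{Notation and convention}

We work over $\C$, and $\chi$ is the Euler characteristic with compact support. It is additive, it can be computed fibrewise along a morphism, and $\chi(Y)=\chi(Y^{\C^*})$ for any variety $Y$ with an action of $\C^*$ \cite{BB}. We put $[b]_+=\max(b,0)$ and apply this entrywise to vectors and matrices. The sum of the entries of a vector $b$ is denoted by $|b|$.

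\section{Locally free modules and filtered representations}\label{s:modules}

In this section we introduce the algebra $H$ and the quiver $\tQ$, and we identify graded locally free modules with associated graded modules of filtered representations.

\subsection{The algebra $H$}

Let $C=(c_{ij})_{i,j\in I}$ be a generalized Cartan matrix, and let $D=\mathrm{diag}(c_i)$ have positive integer entries and be such that $DC$ is symmetric. For $c_{ij}<0$ put $g_{ij}=\gcd(|c_{ij}|,|c_{ji}|)$ and $f_{ij}=|c_{ij}|/g_{ij}$. The orientation $\Omega$ is the choice of an acyclic quiver $Q$ with vertex set $I$, in which $i$ and $j$ are joined by $g_{ij}$ arrows if $c_{ij}<0$ and by none otherwise. We write $j\to i$ if there is an arrow from $j$ to $i$.

\begin{definition}
Add to $Q$ a loop $\eps_i$ at each vertex. Let $\widehat{H}$ be the quotient of the resulting path algebra by the relations
\[
\eps_i^{f_{ji}}\,\alpha=\alpha\,\eps_j^{f_{ij}}\qquad\text{for every arrow $\alpha\colon j\to i$ of $Q$}.
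\]
The algebra $H$ is the quotient of $\widehat{H}$ by the relations $\eps_i^{c_i}=0$.
\end{definition}

A finite-dimensional $H$-module $M$ is \emph{locally free} if each $M_i$ is free over $H_i=\C[\eps_i]/(\eps_i^{c_i})$. The ranks form its \emph{rank vector}. It is \emph{rigid} if $\Ext^1_H(M,M)=0$. A free submodule of a free $H_i$-module is a direct summand, so the quotient of $M$ by a locally free submodule is locally free. We denote by $\Gr_m(M)$ the quasi-projective variety of locally free submodules of rank vector $m\in\N^I$. We denote by $E_i$ the module $H_i$ placed at the vertex $i$.

Put $N=\mathrm{lcm}(c_i)$ and $w_i=N/c_i$. For an arrow $\alpha\colon j\to i$, the symmetry of $DC$ allows us to set
\[
w_\alpha=f_{ji}\,w_i=f_{ij}\,w_j .
\]
Since $f_{ij}$ and $f_{ji}$ are coprime, $w_\alpha=\mathrm{lcm}(w_i,w_j)$, which divides $N$. We grade $\widehat{H}$ and $H$ by
\[
\deg\eps_i=w_i,\qquad\deg\alpha=0 .
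\]
Let $s_\alpha$ be the operator of degree $w_\alpha$ which acts by $\eps_j^{f_{ij}}$ at $j$ and by $\eps_i^{f_{ji}}$ at $i$. The relations of $\widehat{H}$ say that $\alpha$ is $s_\alpha$-linear. The element $t=\sum_i\eps_i^{c_i}$ has degree $N$ and acts at $i$ and $j$ as a power of $s_\alpha$. Hence it is central, and $H=\widehat{H}/(t)$.

\begin{definition}
A \emph{lattice} is a graded $\widehat{H}$-module $L$ such that each $L_i$ is free of finite rank over $\C[\eps_i]$.
\end{definition}

If $X,Y$ are both locally free $H$-modules, or both lattices, we consider the two-term complex
\begin{equation}\label{eq:complex}
\sfC^0(X,Y)=\bigoplus_{i}\Hom_{\C[\eps_i]}(X_i,Y_i)\ \xrightarrow{\ \partial\ }\ \sfC^1(X,Y)=\bigoplus_{\alpha\colon j\to i}\Hom_{\C[s_\alpha]}(X_j,Y_i),
\end{equation}
where $(\partial\phi)_\alpha=\phi_i\alpha-\alpha\phi_j$. An extension of locally free modules splits at each vertex, so in the first case $\mathrm{coker}\,\partial=\Ext^1_H(X,Y)$. In the second case $X_j$ is free over both $\C[\eps_j]$ and $\C[s_\alpha]$. Hence \eqref{eq:complex} is a complex of finitely generated graded free $\C[t]$-modules, whose reduction modulo $t$ is the complex of $X/tX$ and $Y/tY$.

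\subsection{The unfolded quiver}

\begin{definition}
The quiver $\tQ$ has vertex set $\tI=\{(i,a)\mid i\in I,\ a\in\Z/w_i\Z\}$. For each arrow $\alpha\colon j\to i$ of $Q$ and each $a\in\Z/w_\alpha\Z$ it has an arrow $(\alpha,a)\colon(j,a)\to(i,a)$.
\end{definition}

This quiver is acyclic, and $a\mapsto a+1$ defines an automorphism $\sigma$ of it. We identify $I$ with the set of $\sigma$-orbits of vertices. No arrow joins two vertices of the same orbit. Since $g_{ij}w_\alpha/w_j=|c_{ij}|$, we have, for $i\neq j$:
\begin{equation}\label{eq:valency}
\text{each vertex $v\in j$ is joined to the orbit $i$ by exactly $|c_{ij}|$ arrows.}
\end{equation}
For $d\in\Z^{\tI}$ we define $\overline{d}\in\Z^I$ by $\overline{d}_i=\sum_{u\in i}d_u$. For a representation $V$ of $\tQ$ and $l\in\Z$ we define $V[l]$ by $V[l]_{(i,a)}=V_{(i,a+l)}$, and likewise on arrows.

\begin{definition}
A representation $V$ of $\tQ$ is \emph{$\sigma$-rigid} if $\Ext^1_{\tQ}(V,V[l])=0$ for all $l$.
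\end{definition}

\subsection{Filtered representations}

\begin{definition}
A \emph{filtration} of a representation $V$ of $\tQ$ is a family of subspaces $L_{i,n}\subseteq V_{(i,n)}$, for $i\in I$ and $n\in\Z$, such that
\begin{enumerate}
\item[i)] $L_{i,n}\subseteq L_{i,n+w_i}$;
\item[ii)] $L_{i,n}=0$ for $n\ll0$ and $L_{i,n}=V_{(i,n)}$ for $n\gg0$;
\item[iii)] $V_{(\alpha,n)}(L_{j,n})\subseteq L_{i,n}$ for every $\alpha\colon j\to i$.
\end{enumerate}
\end{definition}

The sum $L=\bigoplus_{i,n}L_{i,n}$ is a lattice, on which $\eps_i$ acts by the inclusions in i) and $\alpha$ by the maps in iii). We call
\[
L/tL=\bigoplus_{i,n}L_{i,n}/L_{i,n-N}
\]
the \emph{associated graded module}. It is a locally free $H$-module of rank vector $\overline{\udim V}$.

\begin{lemma}\label{lem:rees}
Every graded locally free $H$-module is the associated graded module of a filtered representation of $\tQ$.
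\end{lemma}

\begin{proof}
Let $M$ be such a module. Choose a homogeneous $H_i$-basis of each $M_i$, and let $L_i$ be the graded free $\C[\eps_i]$-module on this basis. Since $L_j$ is graded free over $\C[s_\alpha]$, the map $\alpha\colon M_j\to M_i$ lifts to an $s_\alpha$-linear map $L_j\to L_i$ of degree zero. This gives a lattice $L$ with $L/tL=M$.

The maps $\eps_i\colon L_{i,n}\to L_{i,n+w_i}$ are injective, and bijective for $n\gg0$. Let $V_{(i,a)}$ be their direct limit over $n\equiv a \bmod w_i$. Let $V_{(\alpha,a)}$ be the limit of the maps $\alpha\colon L_{j,n}\to L_{i,n}$ over $n\equiv a\bmod w_\alpha$. The $L_{i,n}$ then form a filtration of $V$.
\end{proof}

Every $V$ has a \emph{one-step filtration}, with $L_{i,n}=0$ for $n<0$ and $L_{i,n}=V_{(i,n)}$ for $n\geq0$. We denote its associated graded module by $V^\flat$, so that
\[
V^\flat_i=\bigoplus_{0\leq n<N}V_{(i,n)} .
\]
The functor $V\mapsto V^\flat$ is exact and sends the simple representation at $(i,a)$ to $E_i$.

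\begin{example}\label{ex:G2}
In type $G_2$ take $c_1=3$, $c_2=1$ and one arrow $2\to1$. A locally free module is a linear map $\C^{r_2}\to H_1^{r_1}$, and $\tQ$ is of type $D_4$. Let $V$ be the configuration of the three lines spanned by $b_0$, $b_1$, $b_0+b_1$ in a plane. Then $V^\flat$ is the embedding in $H_1^2$ of the span of $b_0$, $\eps_1b_1$, $\eps_1^2(b_0+b_1)$. This module is not rigid.

Now modify the one-step filtration by putting $L_{1,0}=\C b_0$. The associated graded module becomes the embedding of the span of $b_0$, $b_1$, $\eps_1^2b_0+\eps_1b_1$, and this module is rigid.
\end{example}

\section{Recollections on convolution algebras and cluster algebras}\label{s:recollections}

Here we state the results from the literature on which the proofs depend. Path algebras are the case where all $c_i$ equal $1$, so the definitions apply to $\tQ$ as well as to $H$.

\subsection{Convolution algebras}

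For a word $\mathbf{i}=(i_1,\ldots,i_l)$ in $I$ and an $H$-module $M$, let $\Fl_{\mathbf{i}}(M)$ be the variety of flags of submodules
\[
0=M^0\subset M^1\subset\cdots\subset M^l=M\qquad\text{with}\qquad M^k/M^{k-1}\simeq E_{i_k}.
\]
Put $\theta_{\mathbf{i}}(M)=\chi(\Fl_{\mathbf{i}}(M))$. The algebra $\calM(H)$ is the linear span of the functions $\theta_{\mathbf{i}}$. Its product is convolution, which satisfies $\theta_{\mathbf{i}}\star\theta_{\mathbf{j}}=\theta_{\mathbf{i}\mathbf{j}}$.

Let $\frakn$ be the Lie algebra with generators $\mathsf{e}_i$ and relations $(\mathrm{ad}\,\mathsf{e}_i)^{1-c_{ij}}\mathsf{e}_j=0$ for $i\neq j$. Let $\widetilde{\frakn}$ be the corresponding Lie algebra for $\tQ$.

\begin{theorem}\label{thm:known-conv}\hfill
\begin{itemize}
\item[(i)] \cite{GLS3} The assignment $\mathsf{e}_i\mapsto\theta_i$ defines a surjective homomorphism $\eta_H\colon\bfU(\frakn)\to\calM(H)$.
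\item[(ii)] \cite{Sch}, \cite[\S10]{Lus} The homomorphism $\eta_{\tQ}\colon\bfU(\widetilde{\frakn})\to\calM(\tQ)$ is an isomorphism.
\end{itemize}
\end{theorem}

\subsection{Cluster algebras}

Define $B=(b_{ij})$ by $b_{ij}=|c_{ij}|$ if $j\to i$, by $b_{ij}=-|c_{ij}|$ if $i\to j$, and by $b_{ij}=0$ otherwise. Let $\calA$ be the cluster algebra over $R=\Z[y_i^{\pm1}]$ with initial cluster $(x_i)$, exchange matrix $B$ and principal coefficients $(y_i)$. The initial exchange relations are
\[
x_kx_k'=y_k\prod_ix_i^{[b_{ik}]_+}+\prod_ix_i^{[-b_{ik}]_+}.
\]
The \emph{Caldero--Chapoton function} of a locally free module $M$ of rank vector $r$ is
\begin{equation}\label{eq:CC}
X_M=\sum_{m\in\N^I}\chi(\Gr_m(M))\;y^m\,x^{-r+[B]_+m+[-B]_+(r-m)} .
\end{equation}
For instance $X_{E_k}=x_k'$. The \emph{denominator vector} of a nonzero Laurent polynomial $X$ is the vector $r$ such that $x^rX$ is a polynomial in the $x_i$ divisible by none of them.

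For $\tQ$ we write $\widetilde{\calA}$, $x_u$, $y_u$, and $\tb_{uv}=\#\{v\to u\}-\#\{u\to v\}$. We have $X_{V\oplus V'}=X_VX_{V'}$ \cite{CC}. Let $\langle\cdot,\cdot\rangle$ be the Euler form of $\tQ$. The \emph{$c$-vectors} $\gamma_u\in\Z^{\tI}$ of a seed are the columns of the coefficient part of its extended exchange matrix.

\begin{theorem}[\cite{CK}; see \cite{DWZ} for principal coefficients]\label{thm:known-CK}
The assignment $V\mapsto X_V$ is a bijection from the isomorphism classes of indecomposable rigid representations of $\tQ$ to the non-initial cluster variables of $\widetilde{\calA}$. If a cluster consists of $X_{V_1},\ldots,X_{V_l}$ and of the $x_u$ with $u\in S$, then $V_1\oplus\cdots\oplus V_l$ is rigid and vanishes at the vertices of $S$.
\end{theorem}

\begin{theorem}[Speyer--Thomas \cite{ST}]\label{thm:known-ST}
In every seed of $\widetilde{\calA}$, each $c$-vector is either positive or negative, and the entries of the exchange matrix are $\langle\gamma_u,\gamma_v\rangle-\langle\gamma_v,\gamma_u\rangle$. The $c$-vectors can be ordered, with the negative ones first, so that
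\begin{itemize}
\item $\langle\gamma_u,\gamma_u\rangle=1$, and $\langle\gamma_u,\gamma_v\rangle=0$ if $\gamma_u$ comes after $\gamma_v$;
\item $\langle\gamma_u,\gamma_v\rangle\leq0$ if $u\neq v$ and $\gamma_u,\gamma_v$ have the same sign.
\end{itemize}
\end{theorem}

We call a cluster monomial \emph{non-initial} if it involves no initial cluster variable.

\begin{theorem}[\cite{GLS6,Rup}]\label{thm:known-GLS}
A vector $r\in\N^I$ is the rank vector of a rigid (resp.\ indecomposable rigid) locally free $H$-module if and only if it is the denominator vector of a non-initial cluster monomial (resp.\ a non-initial cluster variable) of $\calA$.
\end{theorem}

Indeed, by \cite{GLS6} and \cite{Rup} respectively, both conditions say that $r$ is the dimension vector of a rigid (resp.\ indecomposable rigid) module over a hereditary algebra of type $(C,\Omega)$. This property does not depend on the choice of that algebra \cite{HK}.

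Finally, for $a\in\Z^I$ put $a_\pm=[\pm a]_+$ and define the \emph{standard monomial} $z_a=x^{a_-}(x')^{a_+}$. As $B$ is acyclic and the extended exchange matrix has full rank, the following holds.

\begin{theorem}[Berenstein--Fomin--Zelevinsky \cite{BFZ}]\label{thm:known-BFZ}
The $z_a$ form an $R$-basis of $\calA$, and
\[
\calA=\bigcap_{k\in I}R\big[x_k,\,x_k',\,x_j^{\pm1}\ (j\neq k)\big].
\]
\end{theorem}

\section{The folding procedure and the enveloping algebra}\label{s:folding}

In this section we show that evaluation on the modules $V^\flat$ is an algebra homomorphism, and we deduce the first theorem.

\subsection{The folding homomorphism}

Let $M$ be a graded locally free $H$-module, and let $z\in\C^*$ act by $z^n$ in degree $n$. This operator commutes with the arrows and rescales the $\eps_i$. It therefore acts on the varieties $\Gr_m(M)$ and $\Fl_{\mathbf{i}}(M)$, and the fixed points are the graded submodules and the graded flags.

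\begin{lemma}\label{lem:fixed}
The graded locally free submodules of $V^\flat$ are the modules $U^\flat$, where $U$ runs over the subrepresentations of $V$.
\end{lemma}

\begin{proof}
Let $Y\subseteq V^\flat$ be graded and locally free. For $0\leq a<w_i$, stability under $\eps_i$ gives a chain of $c_i$ subspaces
\[
Y_{i,a}\subseteq Y_{i,a+w_i}\subseteq\cdots\subseteq Y_{i,a+N-w_i}\subseteq V_{(i,a)} .
\]
Their direct sum is a summand of the $H_i$-module $Y_i$, hence is free, and its socle is $Y_{i,a+N-w_i}$. Its dimension is therefore $c_i\dim Y_{i,a+N-w_i}$. So the $c_i$ subspaces all coincide with one subspace $U_{(i,a)}$. Since $w_\alpha$ divides $N$, stability of $Y$ under $\alpha$ means that $U$ is stable under all the arrows $(\alpha,a)$. The converse is clear.
\end{proof}

Denote by $X\mapsto\overline{X}$ the specialization $x_{(i,a)}\mapsto x_i$, $y_{(i,a)}\mapsto y_i$ of Laurent polynomials. By \eqref{eq:valency}, for a representation $V$ with $\overline{\udim V}=r$ we have
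\begin{equation}\label{eq:CCbar}
\overline{X_V}=\sum_{m}\Big(\sum_{\overline{d}=m}\chi(\Gr_d(V))\Big)\,y^m\,x^{-r+[B]_+m+[-B]_+(r-m)} .
\end{equation}

\begin{proposition}\label{prop:fold}
The formula $\Phi(f)(V)=f(V^\flat)$ defines an algebra homomorphism
\[
\Phi\colon\calM(H)\to\calM(\tQ),\qquad \Phi(\theta_i)=\sum_{u\in i}\theta_u .
\]
Moreover $X_{V^\flat}=\overline{X_V}$ for every $V$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:fixed}, the fixed locus of $\Fl_{\mathbf{i}}(V^\flat)$ is the disjoint union of the varieties $\Fl_{\mathbf{u}}(V)$, over all words $\mathbf{u}$ with $u_k\in i_k$ for every $k$. Taking Euler characteristics, we get
\[
\Phi(\theta_{\mathbf{i}})=\sum_{\mathbf{u}}\theta_{\mathbf{u}}=\Phi(\theta_{i_1})\star\cdots\star\Phi(\theta_{i_l}).
\]
This proves the first claim. Likewise the fixed locus of $\Gr_m(V^\flat)$ is $\bigsqcup_{\overline{d}=m}\Gr_d(V)$, and the second claim follows from \eqref{eq:CCbar}.
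\end{proof}

\subsection{The algebra $\calM(H)$}

The next lemma is classical.

\begin{lemma}\label{lem:iota}
The assignment $\mathsf{e}_i\mapsto\sum_{u\in i}\mathsf{e}_u$ defines an injective homomorphism $\iota\colon\bfU(\frakn)\to\bfU(\widetilde{\frakn})$.
\end{lemma}

\begin{proof}
In the Kac--Moody algebra of $\tQ$, let $\mathsf{E}_i,\mathsf{F}_i,\mathsf{H}_i$ be the sums of the Chevalley generators over the orbit $i$. By \eqref{eq:valency},
\[
[\mathsf{E}_i,\mathsf{F}_j]=\delta_{ij}\mathsf{H}_i,\qquad[\mathsf{H}_i,\mathsf{E}_j]=c_{ij}\mathsf{E}_j,\qquad[\mathsf{H}_i,\mathsf{F}_j]=-c_{ij}\mathsf{F}_j .
\]
The triple $(\mathsf{E}_i,\mathsf{H}_i,\mathsf{F}_i)$ is a sum of commuting $\mathfrak{sl}_2$-triples, each acting locally finitely. For $j\neq i$, the element $\mathsf{E}_j$ is a lowest weight vector of weight $c_{ij}$ for it. Hence the $\mathsf{E}_i$ satisfy the Serre relations, and so do the $\mathsf{F}_i$. By the Gabber--Kac theorem \cite[Theorem~9.11]{Kac}, we obtain a homomorphism $\iota$ from the derived Kac--Moody algebra of $C$, whose positive part is $\frakn$.

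The kernel of $\iota$ on $\frakn$ is graded and contains no $\mathsf{e}_i$. A nonzero homogeneous element of minimal height in it would commute with all the negative Chevalley generators, which is impossible by \cite[Lemma~1.5]{Kac}. So $\iota$ is injective on $\frakn$, and on $\bfU(\frakn)$ by the Poincar\'e--Birkhoff--Witt theorem.
\end{proof}

\begin{theorem}\label{thm:enveloping}
The homomorphism $\eta_H\colon\bfU(\frakn)\to\calM(H)$ is an isomorphism.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:fold}, the homomorphisms $\Phi\circ\eta_H$ and $\eta_{\tQ}\circ\iota$ agree on generators. The second is injective by Theorem~\ref{thm:known-conv}(ii) and Lemma~\ref{lem:iota}. Hence the surjection $\eta_H$ is injective.
\end{proof}

\begin{remark}\label{rem:Pi}
Let $\Pi$ be the generalized preprojective algebra of $(C,D)$. In \cite{GLS4}, $\calM(\Pi)$ is defined as the convolution algebra generated by the characteristic functions of the $E_i$, modulo the Serre relations. The surjection $\bfU(\frakn)\to\calM(\Pi)$ is shown there to be bijective if the support conjecture holds. Since $H$ is a quotient of $\Pi$, restriction of functions factors $\eta_H$ through $\calM(\Pi)$. Theorem~\ref{thm:enveloping} therefore gives $\calM(\Pi)\simeq\bfU(\frakn)$ unconditionally.
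\end{remark}

\section{The folding procedure for rigid modules}\label{s:rigid}

As Example~\ref{ex:G2} shows, rigid modules call for filtrations with several steps. Lemma~\ref{lem:fixed} fails for these. In this section we prove that its consequence for Euler characteristics survives.

\subsection{Unfolding a rigid module}

For $r\in\N^I$, let $\Rep_r$ be the vector space of $H$-module structures on the family of free modules $(H_i^{r_i})$. The group $G_r=\prod_i\mathsf{GL}_{r_i}(H_i)$ acts on it, and the orbits are the isomorphism classes. The differential of the orbit map at $M$ is $\partial\colon\sfC^0(M,M)\to\sfC^1(M,M)=\Rep_r$. So a rigid module has an open orbit. In particular it is determined by its rank vector.

\begin{lemma}\label{lem:gradable}
Every rigid locally free $H$-module $M$ admits a grading.
\end{lemma}

\begin{proof}
The grading of the rings $H_i$ extends the action of $G_r$ on $\bigoplus_iH_i^{r_i}$ and on $\Rep_r$ to an action of $G_r\rtimes\C^*$. The open $G_r$-orbit is unique, hence stable under $\C^*$. The stabilizer of $M$ thus surjects onto $\C^*$, and so does one of its maximal tori. Choose a one-parameter subgroup of the stabilizer which projects to $z\mapsto z^l$ with $l\geq1$.

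In the resulting weight decomposition of $M$, the arrows preserve weights and $\eps_i$ raises them by $lw_i$. Placing the space of weight $n$ in degree $\lfloor n/l\rfloor$ gives a grading.
\end{proof}

By Lemmas~\ref{lem:gradable} and~\ref{lem:rees}, we may write a rigid locally free module as $M=L/tL$, where $L$ is a filtration of a representation $V$ of $\tQ$. We keep this notation until the end of the section.

\begin{lemma}\label{lem:sigmarigid}
The representation $V$ is $\sigma$-rigid.
\end{lemma}

\begin{proof}
The map $\partial\colon\sfC^0(L,L)\to\sfC^1(L,L)$ is surjective modulo $t$. It is therefore surjective, by the graded Nakayama lemma.

An $\eps_i$-linear map $L_i\to L_i$ of degree $l$ is a family of linear maps $V_{(i,a)}\to V_{(i,a+l)}$, for $a\in\Z/w_i\Z$, which send $L_{i,n}$ into $L_{i,n+l}$. For $l\gg0$ the last condition is empty. In the same way, for $l\gg0$, an $s_\alpha$-linear map $L_j\to L_i$ of degree $l$ is an arbitrary family of maps $V_{(j,a)}\to V_{(i,a+l)}$, for $a\in\Z/w_\alpha\Z$.

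Thus in degree $l\gg0$ our complex is the standard one whose cokernel is $\Ext^1_{\tQ}(V,V[l])$. This group therefore vanishes for $l\gg0$, and it depends only on $l$ modulo $N$.
\end{proof}

\subsection{Grassmannians}

\begin{proposition}\label{prop:rigid}
For every $m\in\N^I$ we have
\[
\chi(\Gr_m(M))=\sum_{\overline{d}=m}\chi(\Gr_d(V)).
\]
Consequently $X_M=\overline{X_V}$.
\end{proposition}

\begin{proof}
For $k\geq1$, let $\calG_k$ be the variety of graded submodules $U\subseteq L/t^kL$ such that each $U_i$ is free of rank $m_i$ over $\C[\eps_i]/(\eps_i^{kc_i})$. Then $\calG_1=\Gr_m(M)^{\C^*}$, so $\chi(\calG_1)=\chi(\Gr_m(M))$. We show that $\chi(\calG_k)$ is independent of $k$, and then compute it for large $k$.

\subsubsection{Lifting by one step}
Fix $U\in\calG_k$. Let $Y\subseteq M$ be its reduction modulo $t$, and put $Z=M/Y$. Each $U_i$ is a graded direct summand of $L_i/t^kL_i$. We may therefore choose decompositions $L_i=\widehat{Y}_i\oplus\widehat{Z}_i$ into graded free $\C[\eps_i]$-modules such that $\widehat{Y}_i$ reduces to $U_i$. Since $U$ is a submodule, the component $\widehat{Y}_j\to\widehat{Z}_i$ of an arrow $\alpha\colon j\to i$ has the form $t^k\beta_\alpha$, with $\beta_\alpha$ of degree $-kN$. Reducing modulo $t$ gives an element $\beta\in\sfC^1(Y,Z)$ of that degree.

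By Nakayama's lemma, a graded free submodule of $L_i/t^{k+1}L_i$ of rank $m_i$ which reduces to $U_i$ is the graph of a map from $\widehat{Y}_i/t^{k+1}\widehat{Y}_i$ to $\widehat{Z}_i/t^{k+1}\widehat{Z}_i$ vanishing modulo $t^k$. Such a map is $t^k\phi_i$ for a unique $\phi_i\in\Hom_{H_i}(Y_i,Z_i)$ of degree $-kN$. Because $t^{2k}\equiv0 \bmod t^{k+1}$, these graphs form a submodule if and only if $\beta_\alpha+\alpha\phi_j=\phi_i\alpha$ for all $\alpha$, that is,
\begin{equation}\label{eq:lift}
\partial\phi=\beta\qquad\text{in }\sfC^1(Y,Z).
\end{equation}

Restriction to $Y$ and projection to $Z$ define a morphism of complexes $\sfC^\bullet(M,M)\to\sfC^\bullet(Y,Z)$. It is surjective, because each $Y_i$ is a direct summand of $M_i$. As $M$ is rigid, the differential of $\sfC^\bullet(Y,Z)$ is surjective, and it is so in every degree. The solutions of \eqref{eq:lift} of degree $-kN$ thus form a nonempty affine space. Every fibre of the reduction morphism $\calG_{k+1}\to\calG_k$ has Euler characteristic $1$, and so $\chi(\calG_{k+1})=\chi(\calG_k)$.

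\subsubsection{The limit}
Take $k$ so large that $kN$ exceeds the difference of any two degrees occurring in $M$. Then $\sfC^0(Y,Z)$ and $\sfC^1(Y,Z)$ vanish in degrees $\leq-kN$. So do the modules $\Hom_{\C[\eps_i]}(\widehat{Y}_i,\widehat{Z}_i)$ and $\Hom_{\C[s_\alpha]}(\widehat{Y}_j,\widehat{Z}_i)$, which are graded free over $\C[t]$ and reduce to the summands of these spaces. It follows that $\widehat{Y}_i$ is the only graded direct summand of $L_i$ reducing to $U_i$, and that $\beta_\alpha=0$ for all $\alpha$. Hence $\calG_k$ is in bijection with the set of graded submodules $\widehat{Y}\subseteq L$ of rank vector $m$ such that each $L_i/\widehat{Y}_i$ is torsion-free.

These submodules are exactly the sums $\bigoplus_{i,n}W_{(i,n)}\cap L_{i,n}$, where $W$ is a subrepresentation of $V$ with $\overline{\udim W}=m$. The representation $W$ is recovered from the components of large degree. We obtain a bijection
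\[
\bigsqcup_{\overline{d}=m}\Gr_d(V)\longrightarrow\calG_k .
\]
It is a morphism on each of the finitely many locally closed subsets on which the dimensions of the spaces $W_{(i,n)}\cap L_{i,n}$ are constant. So it preserves the Euler characteristic. This proves the first claim, and the second follows from \eqref{eq:CCbar}.
\end{proof}

\section{Cluster variables and the generic basis}\label{s:cluster}

We now fold the seeds of $\widetilde{\calA}$ and compare the outcome with Proposition~\ref{prop:rigid}.

\subsection{Folding of seeds}\label{ss:seeds}

Consider a seed of $\widetilde{\calA}$, with cluster variables $X_u$, exchange matrix $(\tb_{uv})$ and $c$-vectors $\gamma_u$. We call it \emph{stable} if $X_{\sigma u}=\sigma X_u$, $\tb_{\sigma u,\sigma v}=\tb_{uv}$ and $\gamma_{\sigma u}=\sigma\gamma_u$ for all $u,v$. Here $\sigma$ acts by permuting the initial variables and the coordinates. The initial seed is stable.

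\begin{lemma}[cf.\ \cite{Dem,Dup}]\label{lem:admissible}
In the quiver of a stable seed, no arrow joins two vertices of the same orbit, and all the arrows between two given orbits point the same way.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:known-ST}, a set of vertices whose $c$-vectors have the same sign supports no oriented cycle. The sign is constant on each orbit, and the $\sigma$-translates of an arrow inside an orbit contain an oriented cycle. This proves the first claim. Together with Theorem~\ref{thm:known-ST}, it gives $\langle\gamma_u,\gamma_{u'}\rangle=\delta_{uu'}$ for $u,u'$ in one orbit. It also shows that the mutations at the vertices of an orbit commute, and that their composite is again a stable seed.

Suppose that two orbits $i,j$ are joined by arrows in both directions. Then $i\cup j$ supports an oriented cycle, so the two orbits have opposite signs. Say that $i$ is positive. For $u\in i$ and $v\in j$ we have $\langle\gamma_u,\gamma_v\rangle=0$, and hence $\tb_{uv}=-\langle\gamma_v,\gamma_u\rangle$. Mutating at the orbit $i$ gives
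\[
\gamma'_u=-\gamma_u,\qquad\gamma'_v=\gamma_v+\sum_{u'\in i}[\tb_{u'v}]_+\,\gamma_{u'},
\]
and it reverses the arrows between $i$ and $j$. These arrows still contain an oriented cycle, and $\gamma'_u$ is negative, so $\gamma'_v$ is positive. Therefore
\[
0=\langle\gamma'_v,\gamma'_u\rangle=\tb_{uv}-[\tb_{uv}]_+ .
\]
Thus $\tb_{uv}\geq0$ for all $u\in i$ and $v\in j$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:monomials}
Every cluster monomial of $\calA$ has the form $x^b\,\overline{X_V}$, where $V$ is $\sigma$-rigid, $b\in\N^I$, and the supports of $b$ and $\overline{\udim V}$ are disjoint. The factor $x^b$ is the product of the initial variables that it involves.
\end{proposition}

\begin{proof}
View the $c$-vectors of a stable seed as additional rows of its exchange matrix, indexed by a second copy of $\tI$. For an orbit $i$ of rows and an orbit $j$ of columns put $b_{ij}=\sum_{u\in i}\tb_{uv}$, where $v\in j$. The nonzero terms of this sum have the same sign, by Lemma~\ref{lem:admissible} for the exchange matrix and by Theorem~\ref{thm:known-ST} for the additional rows. Hence
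\begin{equation}\label{eq:signs}
\sum_{u\in i}[\pm\tb_{uv}]_+=[\pm b_{ij}]_+ .
\end{equation}
Attach to the seed the matrix $(b_{ij})$ and the Laurent polynomials $\overline{X_u}$, one for each orbit. For the initial seed this gives the initial seed of $\calA$.

Mutation at an orbit $k$ changes the sign of the entries in the rows and columns of $k$. It replaces any other entry $\tb_{uv}$ by
\[
\tb_{uv}+\sum_{p\in k}\big([\tb_{up}]_+[\tb_{pv}]_+-[-\tb_{up}]_+[-\tb_{pv}]_+\big).
\]
Summing over $u\in i$ and using \eqref{eq:signs} twice, we see that $(b_{ij})$ undergoes the mutation at $k$. By \eqref{eq:signs} again, the exchange relation at any $p\in k$ specializes to the exchange relation at $k$. By induction, every seed of $\calA$ comes from a stable seed.

Apply Theorem~\ref{thm:known-CK} to this stable seed. Its non-initial variables are the $X_{V_l}$ for a family of representations $V_l$ with rigid direct sum. The family is stable under $V\mapsto V[1]$, so any direct sum of its members is $\sigma$-rigid. The initial variables of the seed are indexed by a union of orbits, on which all the $V_l$ vanish. Finally, no $\overline{X_{V_l}}$ is an initial variable, because it has a term of positive degree in $y$.
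\end{proof}

\subsection{The Caldero--Chapoton formula}

\begin{lemma}\label{lem:unique}
Let $V$ be a representation of $\tQ$ and let $r=\overline{\udim V}$.
\begin{itemize}
\item[(i)] The denominator vector of $\overline{X_V}$ is $r$.
\item[(ii)] If $V$ and $V'$ are $\sigma$-rigid and $\overline{\udim V'}=r$, then $\overline{X_V}=\overline{X_{V'}}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:CCbar}, $x^r\,\overline{X_V}$ is a polynomial. Fix $i$. Put $m_j=r_j$ if $Q$ contains a path (possibly trivial) from $i$ to $j$, and $m_j=0$ otherwise. There is exactly one subrepresentation $W\subseteq V$ with $\overline{\udim W}=m$. Since $Q$ is acyclic, the $i$-th entry of $[B]_+m+[-B]_+(r-m)$ is zero. So the coefficient of $y^m$ in $x^r\,\overline{X_V}$ is a monomial which does not involve $x_i$.

(ii) The representations $\bigoplus_{l=0}^{N-1}V[l]$ and $\bigoplus_{l=0}^{N-1}V'[l]$ are rigid, and both have dimension $c_ir_i$ at every vertex of the orbit $i$. They are therefore isomorphic. Since $\overline{X_{V[l]}}=\overline{X_V}$, we get $(\overline{X_V})^N=(\overline{X_{V'}})^N$. The two Laurent polynomials thus differ by a root of unity, and they have the same nonzero value at $y=0$.
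\end{proof}

\begin{theorem}\label{thm:CC}
The assignment $M\mapsto X_M$ is a bijection from the isomorphism classes of rigid locally free $H$-modules to the non-initial cluster monomials of $\calA$. It restricts to a bijection from the indecomposable ones to the non-initial cluster variables.
\end{theorem}

\begin{proof}
Let $M$ be a rigid locally free module of rank vector $r$, and let $X$ be a non-initial cluster monomial with denominator vector $r$. By Lemma~\ref{lem:sigmarigid} and Proposition~\ref{prop:rigid}, $X_M=\overline{X_V}$ for a $\sigma$-rigid $V$ with $\overline{\udim V}=r$. By Proposition~\ref{prop:monomials} and Lemma~\ref{lem:unique}(i), $X=\overline{X_{V'}}$ for a $\sigma$-rigid $V'$ with $\overline{\udim V'}=r$. Lemma~\ref{lem:unique}(ii) now gives $X_M=X$.

By Theorem~\ref{thm:known-GLS}, there is such an $X$ for every $M$ and such an $M$ for every $X$. The same holds for indecomposable modules and cluster variables. Finally, $X_M$ determines $r$, and $r$ determines the rigid module $M$.
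\end{proof}

\subsection{The generic basis}

The function $M\mapsto X_M$ is constructible on the vector space $\Rep_r$. It therefore takes a constant value $X^{\mathrm{gen}}_r$ on a dense open subset. For $a\in\Z^I$ we define the \emph{generic Caldero--Chapoton function}
\[
Z_a=x^{a_-}\,X^{\mathrm{gen}}_{a_+}.
\]

\begin{lemma}\label{lem:membership}
We have $X_M\in\calA$ for every locally free $H$-module $M$.
\end{lemma}

\begin{proof}
Let $r$ be the rank vector of $M$. Fix $k\in I$ and put $\widehat{y}_k=y_k\prod_ix_i^{b_{ik}}$. Then $(1+\widehat{y}_k)/x_k$ equals $x'_k$ times a Laurent monomial in the $x_j$ with $j\neq k$. In the term of \eqref{eq:CC} indexed by $m$, the exponent of $x_k$ is $-h$, where
\[
h=r_k-p-p',\qquad p=\sum_{j\to k}|c_{kj}|\,m_j,\qquad p'=\sum_{k\to j}|c_{kj}|\,(r_j-m_j).
\]
Raising $m_k$ by one multiplies the monomial of that term by $\widehat{y}_k$. By Theorem~\ref{thm:known-BFZ}, it is enough to prove the following: for fixed $(m_j)_{j\neq k}$ with $h>0$, the polynomial $\sum_{m_k}\chi(\Gr_m(M))\,T^{m_k}$ is divisible by $(1+T)^h$. Computing $\chi$ fibrewise, we may also fix the components $U_j$, $j\neq k$, of the submodule.

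The conditions on $U_k$ then read $A\subseteq U_k\subseteq A'$. Here $A$ is the $H_k$-submodule generated by the $\alpha(U_j)$ for $\alpha\colon j\to k$, so it has $p$ generators. The submodule $A'$ is the kernel of the natural map
\[
M_k\longrightarrow\bigoplus_{\alpha\colon k\to j}\Hom_{\C[s_\alpha]}(H_k,M_j/U_j)\simeq H_k^{p'} .
\]
By the Smith normal form, $A$ lies in a free summand of $M_k$ of rank at most $p$, and $A'$ contains a free summand of rank at least $r_k-p'$. So we can write $M_k=F\oplus F'$, with $F$ free of rank $h$, $F\subseteq A'$ and $A\subseteq F'$.

Scaling $F$ preserves $A$ and $A'$, and so gives an action of $\C^*$ on the set of possible $U_k$. The fixed points are the sums of an arbitrary free submodule of $F$ and a free submodule of $F'$ lying between $A$ and $A'\cap F'$. The variety of free submodules of rank $l$ of $F$ has Euler characteristic $\binom{h}{l}$. This produces the factor $(1+T)^h$.
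\end{proof}

\begin{theorem}\label{thm:basis}
The elements $Z_a$, for $a\in\Z^I$, form an $R$-basis of $\calA$ which contains all cluster monomials.
\end{theorem}

\begin{proof}
Both $Z_a$ and the standard monomial $z_a$ are polynomials in $y$. Their homogeneous parts of lowest and of highest total degree in $y$ are, in both cases,
\[
x^{g(a)}\quad\text{and}\quad y^{a_+}x^{g'(a)},\qquad\text{where}\quad g(a)=-a+[-B]_+a_+,\quad g'(a)=-a+[B]_+a_+ .
\]
Since $Q$ is acyclic, the matrices $[\pm B]_+$ are strictly triangular for a suitable order on $I$. Hence $g$ and $g'$ are injective.

By Lemma~\ref{lem:membership} and Theorem~\ref{thm:known-BFZ}, $Z_a$ is a finite integral combination of the elements $y^bz_{a'}$ with $a',b\in\Z^I$. The lowest parts of these elements are distinct monomials, and so are their highest parts. Comparing lowest parts shows that $|b|\geq0$ in every term that occurs. Comparing highest parts shows that $z_a$ occurs with coefficient $1$, and that every other term has $|b|+|a'_+|<|a_+|$. Therefore
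\[
Z_a\in z_a+\sum_{|a'_+|<|a_+|}R\,z_{a'} .
\]
By induction on $|a_+|$, the $Z_a$ form a basis.

By Proposition~\ref{prop:monomials} and Theorem~\ref{thm:CC}, a cluster monomial has the form $x^bX_M$, where $M$ is rigid and its rank vector $r$ has support disjoint from that of $b$. The orbit of $M$ is open, so $X_M=X^{\mathrm{gen}}_r$. The cluster monomial is thus equal to $Z_{r-b}$.
\end{proof}

\end{document}
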